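\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\bS{\mathbb{S}}
\def\sP{\mathcal{P}}\def\e{\mathrm{e}}\def\rd{\mathrm{d}}\def\id{\mathbf{1}}
\newcommand{\gp}[2]{(#1\,|\,#2)}

\begin{document}

\begin{center}
{\large\bf Limit set and critical exponents of the contact process\\ on hyperbolic groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.} Consider a symmetric contact process on an arbitrary Cayley graph of a nonelementary hyperbolic group $\Gamma$, with thresholds $\lambda_1$ and $\lambda_2$ for global and local survival. We show that its Green function is finite at $\lambda_2$ and satisfies Ancona's inequalities uniformly up to $\lambda_2$. For $\lambda\in(\lambda_1,\lambda_2]$, on the event of survival, the infected sites accumulate on a subset of $\partial\Gamma$ of Hausdorff dimension $h(\lambda)=\log_aH(\lambda)$, where $H(\lambda)$ is the growth rate of the Green function and $a$ is the visual parameter. The function $h$ is continuous, strictly increasing and at most $\frac12\dim_H\partial\Gamma$. Moreover,
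\[
h(\lambda_2)-h(\lambda)\asymp\sqrt{\lambda_2-\lambda},\qquad \P_{\lambda_2}(\text{the origin is infected at time }t)\asymp(1+t)^{-3/2}.
\]
Thus the exponents known for branching random walks persist in the presence of interaction. No large-degree or spread-out hypothesis is made.

\tableofcontents

\section{Introduction and main results}

Let $\Gamma$ be an infinite group with identity $e$, let $S\not\ni e$ be a finite symmetric generating set, and let $\mu$ be a symmetric probability with support $S$. In the \emph{contact process} with rate $\lambda>0$, an infected site $x$ recovers at rate $1$ and infects $y$ at rate $\lambda\mu(x^{-1}y)$. Let $\xi_t$ be the set of infected sites at time $t$, with $\xi_0=\{e\}$. The process \emph{survives} if $\xi_t\ne\emptyset$ for all $t$, and \emph{survives locally} if $e\in\xi_t$ for arbitrarily large $t$. Let $\lambda_1\le\lambda_2$ be the infima of the rates at which these events have positive probability. Between the two thresholds a surviving infection drifts to infinity. One would like to know how much of the boundary it reaches, and how it behaves at $\lambda_2$.

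If particles on the same site are not merged, the model becomes a branching random walk (BRW), and the answers are known. Hueter and Lalley~\cite{HL} computed the dimension of the limit set on free groups. Sidoravicius, Wang and Xiang~\cite{SWX} treated all nonelementary hyperbolic groups: below the recurrence threshold the dimension is given by the growth rate of the Green function, is at most half that of the boundary, and has critical exponent $1/2$. Dussaule, Wang and Yang~\cite{DWY} proved the dimension formula at the threshold. These results rest on Gou\"ezel's extension~\cite{G} of Ancona's inequalities~\cite{A} to the spectral radius, which also gives the local limit theorem with exponent $3/2$.

For the contact process, the corresponding theory was developed on trees.

\begin{thmA}[\cite{P,St,Z,LS98,Sch,L99}; see also \cite{Li}]
On the regular tree of degree $k+1\ge3$ with uniform $\mu$, we have $\lambda_1<\lambda_2$ and there is no local survival at $\lambda_2$. For $\lambda\in(\lambda_1,\lambda_2]$, the probability of ever infecting a given site at distance $n$ is $\beta(\lambda)^{n+o(n)}$, and on survival the limit set has dimension $\log_a(k\beta(\lambda))$. This dimension is continuous and strictly increasing, and at $\lambda_2$ it is half that of the boundary.
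\end{thmA}

See~\cite{Hu} for anisotropic rates on trees, and~\cite{HP} for a similar dimension jump in percolation on products with a tree. Lalley's survey~\cite{L06} compares these models and relates the exponent $1/2$ for BRW to the exponent $3/2$ of the heat kernel. It is natural to ask whether the exponents are universal in the strong sense that they depend neither on the hyperbolic group nor on the presence of interaction.

There are two obstacles. The proofs on trees use cut vertices and the symmetries of the tree, which a surface group, for instance, does not have. The proofs for BRW use the fact that the mean evolves by a random walk semigroup. For the contact process the mean is only submultiplicative, and it is not even clear that the Green function is finite at $\lambda_2$. We overcome both obstacles.

From now on $\Gamma$ is a nonelementary hyperbolic group, $d$ is the word metric of $S$, $|x|=d(e,x)$, and $\bS_n$ and $B_n$ are the sphere and ball of radius $n$ about $e$. Let $\mathsf v=\lim n^{-1}\log|\bS_n|$. Let $d_a$ be a visual metric on $\partial\Gamma$ with parameter $a>1$, so that $\dim_H\partial\Gamma=\mathsf v/\log a$ by~\cite{C}. Let $\sP=\bigcup_t\xi_t$ be the \emph{trace}, let $M_n=|\sP\cap\bS_n|$, and let the \emph{limit set} $\Lambda\subset\partial\Gamma$ be the set of accumulation points of $\sP$. Define
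\[
G_\lambda(x,y)=\int_0^\infty\P_\lambda(x^{-1}y\in\xi_t)\,\rd t,\qquad
H(\lambda)=\limsup_{n\to\infty}\Big(\sum_{x\in\bS_n}G_\lambda(e,x)\Big)^{1/n}.
\]
We write $f\asymp f'$ if $f/f'$ lies between two positive constants that depend only on $(\Gamma,S,\mu)$.

\begin{thm}\label{T:1}
We have $G_{\lambda_2}(e,e)<\infty$. In particular, there is no local survival at $\lambda_2$. Uniformly in $\lambda\in[1/2,\lambda_2]$, in $x,z\in\Gamma$, and in $y$ on a geodesic from $x$ to $z$,
\[
\P_\lambda(x\in\sP)\asymp G_\lambda(e,x),\qquad G_\lambda(x,z)\asymp G_\lambda(x,y)\,G_\lambda(y,z).
\]
\end{thm}

\begin{thm}\label{T:2}
We have $1=H(\lambda_1)<H(\lambda_2)\le\e^{\mathsf v/2}$. For $\lambda\in(\lambda_1,\lambda_2]$, almost surely on the event of survival,
\[
\limsup_{n\to\infty}M_n^{1/n}=H(\lambda),\qquad \dim_H(\Lambda,d_a)=\log_aH(\lambda)\le\tfrac12\dim_H\partial\Gamma,
\]
whereas $\Lambda=\partial\Gamma$ almost surely on survival if $\lambda>\lambda_2$. For $1/2\le\lambda<\lambda'\le\lambda_2$,
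\begin{equation}\label{e:main}
\log H(\lambda')-\log H(\lambda)\asymp\sqrt{\lambda_2-\lambda}-\sqrt{\lambda_2-\lambda'} .
\end{equation}
In particular, the growth rate and the dimension are continuous and strictly increasing, and they have critical exponent $1/2$ at $\lambda_2$.
\end{thm}

\begin{thm}\label{T:3}
For all $t\ge0$, we have $\P_{\lambda_2}(e\in\xi_t)\asymp(1+t)^{-3/2}$.
\end{thm}

\begin{remark}
\begin{enumerate}[(i)]
\item The generating set is arbitrary, so the theorems cover every symmetric irreducible finite-range kernel. The symmetry of $\mu$ is used throughout.
\item These exponents concern $\lambda_2$, where the infection grows exponentially. They are different from the exponents at $\lambda_1$ studied in~\cite{Sch,BW}.
\item Our estimates are two-sided bounds. For BRW, \cite{SWX,G} also show that the ratios converge. We do not prove this, and leave it as a conjecture.
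\end{enumerate}
\end{remark}

\begin{conj}
The quantities $(H(\lambda_2)-H(\lambda))/\sqrt{\lambda_2-\lambda}$ and $t^{3/2}\,\P_{\lambda_2}(e\in\xi_t)$ converge as $\lambda\uparrow\lambda_2$ and $t\to\infty$ respectively.
\end{conj}

The proofs have four parts.
\begin{enumerate}[(1)]
\item The backscattering principle of Lalley and Sellke~\cite{LS97,LS98}, together with a bound on product sets, shows that the hitting probabilities at $\lambda_2$ belong to weak $\ell^2$. The main new step passes from hitting probabilities to occupation times. A site that stays infected for a long time makes many independent attempts to infect distant sites. This would make the hitting probabilities decay more slowly than their own critical exponent allows. It follows that the mean occupation time truncated at $L$ has $\ell^p$ norm at most $L^{o(1)}$.
\item We prove Ancona's inequality with a constant that is polynomial in $\|G\|_p$, using only upper bounds on the two-point function. The scheme combines Ancona's iteration~\cite{A} with Gou\"ezel's Hilbert--Schmidt estimate between barriers~\cite{G}. As in~\cite{GGPY}, we use that paths far from a geodesic have small steps in the visual metric. Together with (1) this gives $\|G\|_p\le C\|G\|_p^{1/2}$, and Theorem~\ref{T:1} follows.
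\item With Theorem~\ref{T:1} in hand, we compute the dimension by adapting the coverings and energy estimates of~\cite{SWX,DWY}.
\item We verify a weighted form of the triangle condition of~\cite{AN,BW}. It shows that $\partial_\lambda(\lambda G)$ is comparable with the matrix square of $G$, as for a random walk. The exponents then come from a differential inequality of the type used by Gou\"ezel and Lalley~\cite{GL}.
\end{enumerate}

The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $(\Gamma,S,\mu)$ and on auxiliary parameters fixed at the time, and never on $\lambda$ or on the discount $s$ introduced below. Preliminaries are in \S\ref{s:pre}. Parts (1) and (2) occupy \S\ref{s:anc}, and their consequences for the Green function are collected in \S\ref{s:growth}. Parts (3) and (4) are in \S\ref{s:dim} and \S\ref{s:exp}.

\section{Preliminaries}\label{s:pre}

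\subsection{Hyperbolic groups}

Let $\gp xy_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ and $\gp xy=\gp xy_e$. Fix a spanning tree of geodesics rooted at $e$, let $[e,x]$ be its path to $x$, and put $[x,y]=x[e,x^{-1}y]$. Choose an integer $\delta\ge1$ such that
\[
\gp xy_w\ge\min\{\gp xz_w,\gp zy_w\}-\delta,\qquad d(w,[x,y])\le\gp xy_w+4\delta
\]
for all points. We use three known facts.
\begin{enumerate}[(H1)]
\item (\cite{GH}; see \cite[\S2.1]{SWX}.) For some $\alpha>0$ there is a metric $d_*$ on the compact space $\Gamma\cup\partial\Gamma$ with $d_*(x,y)\asymp\e^{-\alpha\gp xy}$ for $x\ne y$. By the triangle inequality, if a connected set $V$ of vertices contains $x\ne y$, then
$\sum_{b\in V}\e^{-\alpha d(w,b)}\ge c\,\e^{-\alpha\gp xy_w}$ for every $w$.
\item (\cite[Lemma 2.4]{G}.) There is an integer $c_0$ such that for all $x,y$, some $h\in B_{c_0}$ satisfies $|xhy|\ge|x|+|y|$.
\item (Rapid decay, \cite{dlH}.) There is $k_0$ such that convolution by a function $f$ supported on $\bS_n$ has norm at most $C(1+n)^{k_0}\|f\|_2$ on $\ell^2(\Gamma)$.
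\end{enumerate}

Given $[x,z]$, put $\phi(b)=\gp bz_x$. This function is $1$-Lipschitz and equals arclength on $[x,z]$. For $w\in[x,z]$ we have $\gp bx_w-\gp bz_w=\phi(w)-\phi(b)$. Since $\gp xz_w=0$, it follows that
\begin{equation}\label{e:sep}
\phi(b)<\phi(w)-2\delta\ \text{ and }\ \phi(b')>\phi(w)+2\delta\quad\Longrightarrow\quad\gp b{b'}_w\le2\delta .
\end{equation}
A point $y\in[x,z]$ with $|\phi(y)-\phi(b)|\le1/2$ is called a \emph{projection} of $b$. The same identity gives
\begin{equation}\label{e:proj}
\gp b{y'}_y\le\kappa:=\delta+1\qquad\text{for all }y'\in[x,z].
\end{equation}

The next lemma is in the spirit of the separators of Fujiwara and Sela~\cite{FS} and of Hutchcroft's supporting hyperplane theorem~\cite{H19}. It matters that its constants do not depend on the diameters of the sets.

\begin{lemm}\label{L:prod}
There are an integer $c_1$ and a constant $C_1\ge1$ such that, with $B=B_{c_1}$, we have $|XBY|\ge|X||Y|/C_1$ for all finite $X,Y\subset\Gamma$.
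\end{lemm}

\begin{proof}
Let $R=c_0+2\delta$ and $M=|B_{2R}|$. Choose $D>R$ such that $\bS_D$ contains $(M+2)|B_{c_0}|$ points at mutual distance greater than $4R$. By (H2) and the pigeonhole principle, every $x$ has $M+2$ \emph{successors} $w$, at mutual distance greater than $4R$, with $|w|\ge|x|+D$ and $d(x,w)\le D+c_0$. They satisfy $\gp xw\ge|x|-c_0$. At the cost of a constant factor, we may assume that distinct points of $X$ are more than $2(D+R)$ apart. Call a successor $w$ of $x\in X$ \emph{blocked} if $\gp w{x'}\ge|x|+D-R$ for some $x'\in X$.

Suppose that all the successors $w_i$ of $x$ are blocked, by points $x_i$. For $i\ne j$ we have $\gp{w_i}{w_j}<|x|+D+c_0-2R$, and hence $\gp{x_i}{x_j}<|x|+D-R$. So the paths $[e,x_i]$ pass through $M+2$ distinct vertices at level $|x|+D-R$. At level $|x|$ they are within $2R$ of $x$, so they pass through at most $M$ vertices. Thus the tree $\bigcup_{x'\in X}[e,x']$ branches at least twice, counted with multiplicity, within distance $D+R$ of $x$. It branches fewer than $|X|$ times in all. Therefore at least half of the points $x\in X$ have an unblocked successor $w(x)$.

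For such an $x$ and for $y\in Y$, let $z=w(x)hy$ with $h$ given by (H2). Then $\gp{w(x)}z\ge|w(x)|-c_0$. Suppose that the same $z$ arises from $x\neq x'$, with $|x|\le|x'|$. Applying hyperbolicity to the chain $x,w(x),z,w(x'),x'$ gives $\gp x{x'}\ge|x|-R$. Since $d(x,x')>2(D+R)$, this forces $|x'|\ge|x|+D$. The chain $w(x),z,w(x'),x'$ then gives $\gp{w(x)}{x'}\ge|x|+D-R$, so $w(x)$ is blocked, a contradiction. Hence $z$ determines $x$, and it determines $y$ up to $|B_{c_0}|$ choices. Take $c_1=D+2c_0$.
\end{proof}

\subsection{Contact processes on hyperbolic groups}

We use the graphical representation~\cite{Li}. Each line $\{x\}\times\R$ carries Poisson recovery marks of rate $1$, and arrows from $x$ to $y$ occur at rate $\lambda\mu(x^{-1}y)$. An \emph{infection path} moves forward in time, may follow arrows, and avoids recovery marks. Write $(x,r)\to(y,t)$ if such a path joins the two points. Put
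\[
T_t(x,y)=\P\big((x,0)\to(y,t)\big),
\]
with $T_t=0$ for $t<0$. Time reversal gives $T_t(x,y)=T_t(y,x)$.

We identify a left-invariant matrix $f(x,y)$ with the function $f(x)=f(e,x)$. Juxtaposition of matrices is the matrix product, $\|\cdot\|$ is the operator norm on $\ell^2(\Gamma)$, and $*$ is convolution \emph{in time}. The Markov property gives
\begin{equation}\label{e:markov}
T_t(x,y)T_{t'}(y,z)\le T_{t+t'}(x,z)\le(T_tT_{t'})(x,z).
\end{equation}
Let $P(x,y)=\mu(x^{-1}y)$. Comparison with BRW gives $T_t\le\e^{t(\lambda P-I)}$ entrywise, so $\lambda_1\ge1$. Comparison with the process on a geodesic line gives $\lambda_2<\infty$. Unless stated otherwise, $\lambda\in[1/2,\lambda_2]$. The BRW bound also gives $\varepsilon_0>0$ such that
\begin{equation}\label{e:speed}
T_t(x)\le|S|^{-|x|}\qquad\text{for }t\le\varepsilon_0|x|.
\end{equation}

Let $\tau_x$ be the first time at which $x$ is infected. For $s\in[0,1]$ define
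\[
g_t=\e^{-st}T_t,\quad N_x=\int_0^\infty\e^{-st}\id_{\{x\in\xi_t\}}\rd t,\quad G(x)=\E N_x=\int g_t(x)\,\rd t,\quad u(x)=\E[\e^{-s\tau_x};\tau_x<\infty].
\]
We write $g(x,y)$ and $T(x,y)$ for the corresponding functions of time. For $s=0$ we have $G=G_\lambda$ and $u(x)=\P(x\in\sP)$. All these quantities increase with $\lambda$ and decrease with $s$.

Fix $K>1$ such that $g_n(x)\ge K^{-n}$ whenever $|x|\le n$. From~\eqref{e:markov} and $T_t(e)\ge\e^{-t}$ we get the Harnack inequalities
\begin{equation}\label{e:harnack}
g_t(x,y)\le K^ng_{t+n}(x,y')\ \text{ if }d(y,y')\le n,\qquad g_t(x,y)\le C\big(g(x,x)*g(x,y)\big)(t+1).
\end{equation}
The strong Markov property gives
\begin{equation}\label{e:u}
u(xy)\ge u(x)u(y),\qquad K^{-|x|}\le u(x)\le2G(x).
\end{equation}
It also shows that $G_\lambda(e,e)=\infty$ whenever local survival has positive probability.

We use two standard tools. The BK inequality~\cite{BG} says that the probability that several prescribed connections are realized by disjoint infection paths is at most the product of their probabilities. The Mecke formula~\cite[Chapter 4]{LP} evaluates the expectation of a sum over arrows by integrating against their intensity.

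\begin{lemm}\label{L:diag}
\begin{enumerate}[(i)]
\item Let $x_0,\dots,x_n$ be sites with $x_{k-1}\ne x_k$. The probability that some infection path from $(x,0)$ to $(z,t)$ visits them in this order is at most
\[
\e^{st}\,C^{n+1}\big(g(x,x_0)*g(x_0,x_1)*\dots*g(x_n,z)\big)(t+n+1).
\]
\item $\displaystyle\P(x\in\xi_t,\,y\in\xi_{t'})\le C\sum_b\int T_r(b)\,T_{t+1-r}(b,x)\,T_{t'+1-r}(b,y)\,\rd r$. In particular,
\[
\E[N_xN_y]\le C\sum_bG(b)G(b,x)G(b,y).
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Sum over the arrows by which the path enters the sites $x_k$. The pieces between them occupy disjoint time intervals and are independent. By~\eqref{e:harnack}, moving the end of a piece from the tail of an arrow to its head costs a factor $K$ and one unit of time. If the visit to $x_0$ is the initial stay at $x$, use the second inequality in~\eqref{e:harnack} instead.

(ii) This is the tree-graph bound of~\cite{AN}. Let $t\le t'$ and take paths to $(x,t)$ and $(y,t')$. If they agree at time $t$, the contribution is at most $T_t(x)T_{t'-t}(x,y)$. This is bounded by a constant times the part $b=x$, $r\in[t,t+1]$ of the right side. Otherwise the paths separate for the last time at an arrow leaving some point $(b,r)$. Apply the Mecke formula, the BK inequality and~\eqref{e:harnack}.
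\end{proof}

\section{Ancona inequalities}\label{s:anc}

In this section we prove the following time-resolved form of Theorem~\ref{T:1}.

\begin{thm}\label{T:anc}
The following hold uniformly in $\lambda\in[1/2,\lambda_2]$ and $s\in[0,1]$.
\begin{enumerate}[(i)]
\item $G(x)\le C\e^{-\gamma|x|}$ for some $\gamma>0$, and $\sum_xG(x)^3\le C$.
\item For each $\kappa'$ there is a measure $\sigma$ on $\R$, of total mass at most $C(\kappa')$ and independent of $x,y,z$, such that
\begin{equation}\label{e:anc}
g(x,z)\le\sigma*g(x,y)*g(y,z)\qquad\text{whenever }\gp xz_y\le\kappa'.
\end{equation}
In particular, $G(x,z)\le CG(x,y)G(y,z)$ for such points.
\item $G(x)\asymp u(x)$. In particular, $G(xy)\ge cG(x)G(y)$ for all $x,y$.
\end{enumerate}
\end{thm}

\subsection{Hitting probabilities and occupation times}

In this subsection $s=0$. Let $K_1=K^{c_1}$. For $q\ge0$ consider the property
\[
(\mathrm W_q)\qquad|\{x:u(x)>\beta\}|\le C_1(K_1/\beta)^q\quad\text{for all }\beta\in(0,1).
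\]

\begin{lemm}\label{L:block}
Suppose that $q>0$ and $(\mathrm W_q)$ fails. Then there are a finite set $Z$, a time $t_0$ and $\pi\in(0,1/2]$ such that $T_{t_0}(z)>\pi$ for all $z\in Z$, and the $n$-fold product set satisfies $|Z^n|\ge(2\pi^{-q})^n$ for all $n$.
\end{lemm}

\begin{proof}
There are $\beta$, a finite set $X$ with $|X|(\beta/K_1)^q>C_1$, and an integer $t_1$ such that $\P(\tau_x\le t_1)>\beta$ for $x\in X$. Put $t_2=t_1+c_1$. By Lemma~\ref{L:prod}, the set $(XB)^m$ has at least $(|X|/C_1)^m$ elements. Each of them is infected by time $mt_2$ with probability at least $(\beta/K_1)^m$, and once infected it stays so for a unit of time with probability $\e^{-1}$. By the pigeonhole principle there are an integer $t\le mt_2$ and a set $Y$ with
\[
|Y|\ge\frac{(|X|/C_1)^m}{mt_2},\qquad T_t(y)\ge\frac{(\beta/K_1)^m}{\e\, mt_2}\quad(y\in Y).
\]
Take $Z=YB$, $t_0=t+c_1$ and $\pi=(\beta/K_1)^m/(3K_1mt_2)$. Then $|Z^n|\ge(|Y|/C_1)^n$, and $|Y|\pi^q\ge2C_1$ if $m$ is large.
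\end{proof}

\begin{lemm}[Backscattering]\label{L:back}
Property $(\mathrm W_2)$ holds at $\lambda_2$.
\end{lemm}

\begin{proof}
An infection path uses finitely many arrows, so $u(x)$ is left-continuous in $\lambda$. It therefore suffices to show that the failure of $(\mathrm W_2)$ at a rate $\lambda$ implies local survival at that rate. Take $Z,t_0,\pi$ from Lemma~\ref{L:block} with $q=2$. Choose $R$ so that for each $z\in Z$, the connection $(e,0)\to(z,t_0)$ occurs inside $B_R$ with probability at least $\pi$.

Make the disjoint union of $Z^0,\dots,Z^n$ into a tree by choosing, for each $w\in Z^j$, a parent $w'\in Z^{j-1}$ with $w\in w'Z$. Let $m(w)$ be the number of descendants of $w$ at level $n$, and let $\beta=\frac32\pi^{-2}$. Choose a vertex $w$, at level $k$ say, that maximizes $m(w)\beta^k$. Comparison with the root gives $m(w)\ge(4/3)^n$, so $n'=n-k$ tends to infinity with $n$. Pick a uniform descendant of $w$ at level $n$, and translate the branch leading to it by $w^{-1}$. This gives a law $\nu$ on sequences $\mathbf w=(w_0=e,w_1,\dots,w_{n'})$ with increments in $Z$. By maximality, $\nu(w_j=b)\le\beta^{-j}$ for all $j$ and $b$.

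Let $E_{\mathbf w}$ be the event that, for every $1\le j\le n'$, the connections
\[
(w_{j-1},(j-1)t_0)\to(w_j,jt_0),\qquad(w_j,(2n'-j)t_0)\to(w_{j-1},(2n'-j+1)t_0)
\]
occur inside $w_{j-1}B_R$. These $2n'$ events are independent. By time reversal, each has probability at least $\pi$. If $j$ is the last index with $d(w_j,w'_j)\le2R$, then
\[
\P(E_{\mathbf w}\cap E_{\mathbf w'})\le\pi^{-2(j+1)}\P(E_{\mathbf w})\P(E_{\mathbf w'}).
\]
So $Y=\sum_{\mathbf w}\nu(\mathbf w)\id_{E_{\mathbf w}}/\P(E_{\mathbf w})$ satisfies $\E Y=1$ and $\E Y^2\le|B_{2R}|\sum_j\beta^{-j}\pi^{-2(j+1)}=3|B_{2R}|\pi^{-2}$. Hence $T_{2n't_0}(e)\ge\P(Y>0)$ is bounded below for arbitrarily large $n'$. Local survival follows from Fatou's lemma.
\end{proof}

\begin{lemm}\label{L:occ}
Let $\lambda=\lambda_2$, $p>2$ and $\varepsilon>0$. There is $C=C(p,\varepsilon)$ such that for all $L\ge1$,
\[
\Big(\sum_x\E[N_x\wedge L]^p\Big)^{1/p}\le CL^\varepsilon .
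\]
\end{lemm}

\begin{proof}
We first show that for all $x,z$ and $t>0$,
\begin{equation}\label{e:attempt}
u(xz)\ge\tfrac13\,\E\big[\big(T_t(z)N_x/t\big)\wedge1\big].
\end{equation}
Let $\tau^{(1)}=\tau_x$, and let $\tau^{(i+1)}$ be the first time at or after $\tau^{(i)}+t$ at which $x$ is infected. If $J$ of these times are finite, then $N_x\le tJ$. Say that attempt $i$ succeeds if $\tau^{(i)}<\infty$ and $(x,\tau^{(i)})\to(xz,\tau^{(i)}+t)$. Given the past at $\tau^{(i)}<\infty$, this has probability $\beta=T_t(z)$, and the outcome is known at time $\tau^{(i+1)}$. Let $Y$ count the successes among the first $k=\lceil1/\beta\rceil$ attempts. Then
\[
\E Y=\beta\,\E[J\wedge k]\ge\E[\beta J\wedge1],\qquad\E Y^2\le(1+2(k-1)\beta)\,\E Y\le3\,\E Y .
\]
Since $u(xz)\ge\P(Y>0)\ge(\E Y)^2/\E Y^2$, we obtain~\eqref{e:attempt}.

The exponents for which $(\mathrm W_q)$ holds form a closed half-line. Let $q$ be its endpoint. Then $q\le2$ by Lemma~\ref{L:back}, and $q>0$ because $\Gamma$ is infinite. Fix $q'\in(0,q)$, and take $Z,t_0,\pi$ from Lemma~\ref{L:block} for the exponent $q'$. Let $n\ge1$ be minimal with $\pi^n\le1/L$, and put $t=nt_0+c_1$. For $z\in BZ^n$ we have $T_t(z)\ge\pi^n/K_1$, so~\eqref{e:attempt} gives
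\[
u(xz)\ge c\,n^{-1}\pi^n\,\E[N_x\wedge L].
\]
Let $X$ be a finite set on which $\E[N_x\wedge L]>\beta$. By Lemma~\ref{L:prod} and $(\mathrm W_q)$,
\[
|X|\,\pi^{-q'n}\le C_1|XBZ^n|\le C(n\pi^{-n}/\beta)^q .
\]
Thus $|X|\le Cn^qL^{q-q'}\beta^{-q}$. Since $p>q$, the $\ell^p$ norm in the statement is at most $CnL^{1-q'/q}$. As $n\le1+\log_2L$, it remains to take $q'$ close to $q$.
\end{proof}

\subsection{A quantitative Ancona inequality}

Fix $p\in(2,3]$ with $|S|^{1-2/p}\le\e^{\alpha/4}$, and put $A=2+\|G\|_p$.

\begin{prop}\label{P:anc}
Suppose that $A<\infty$.
\begin{enumerate}[(i)]
\item Inequality~\eqref{e:anc} holds with a measure $\sigma$ of mass at most $A^{C(\kappa')}$.
\item Let $s=0$. There are $r$ and $C'$, depending on $A$, with the following property. For every $z$, the probability that some infection path from $(e,0)$ reaches $z$ without coming within distance $r$ of the middle third of $[e,z]$ is at most $C'|S|^{-2|z|}$.
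\end{enumerate}
\end{prop}

\begin{proof}
Put $\ell=8\delta+6$. By~\eqref{e:harnack} we may assume that $y\in[x,z]$ and $d(y,z)\ge\ell$. Let $y_j\in[x,z]$ be the point with $\phi(y_j)=\phi(y)+j\ell$. It exists for $j$ in a range $j_-\le j\le j_+$ with $j_-\le0<j_+$.

\emph{Step 1: crossing slabs.} Consider an infection path from $x$ to $z$. For $j_-<j<j_+$, take the first step at which $\phi>\phi(y_j)+2\delta+1$, and the last earlier step at which $\phi<\phi(y_j)-2\delta-1$. Let $V_j$ be the set of sites visited strictly between these two steps. Put $V_{j_-}=\{x\}$ and $V_{j_+}=\{z\}$. These pieces of the path are traversed in order. By~\eqref{e:sep} with $w=y_j$, and by (H1),
\begin{equation}\label{e:floyd}
\sum_{b\in V_j}\e^{-\alpha d(y_j,b)}\ge c\qquad(j_-<j<j_+).
\end{equation}
By~\eqref{e:sep} with $w$ the midpoint of $y_j$ and $y_{j+1}$,
\begin{equation}\label{e:far}
d(b,b')\ge d(b,y_j)+d(y_{j+1},b')-2\ell\qquad(b\in V_j,\ b'\in V_{j+1}).
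\end{equation}

\emph{Step 2: decomposition.} Fix an integer $r\ge\ell$. Call $j$ \emph{near} if $V_j$ meets $y_jB_r$. The indices $j_\pm$ are near. Let $i\le0<j$ be consecutive near indices, and let $n=j-i$. By~\eqref{e:floyd},
\[
1\le C^n\sum_{b_0,\dots,b_n}\ \prod_{k=1}^{n-1}\e^{-\alpha|b_k|}\ \id\{y_{i+k}b_k\in V_{i+k}\text{ for }0\le k\le n\}.
\]
Here and below, such sums are over $b_0,b_n\in B_r$ and $b_1,\dots,b_{n-1}\notin B_r$. Define the functions of time
\begin{align*}
f(b,b')&=\sum_{h\in\bS_\ell}g(b^{-1}hb')\,\id\{|b^{-1}hb'|\ge|b|+|b'|-2\ell\},\\
F_n&=\sum_{b_0,\dots,b_n}\ \prod_{k=1}^{n-1}\e^{-\alpha|b_k|}\ f(b_0,b_1)*\dots*f(b_{n-1},b_n).
\end{align*}
They do not depend on $x,y,z$. Apply Lemma~\ref{L:diag}(i) to the sites $y_{i+k}b_k$, and use~\eqref{e:far}. The first and last of these sites are within $n\ell+r$ of $y$, so~\eqref{e:harnack} moves them to $y$. It follows that paths with the given $i,j$ contribute to $g_t(x,z)$ at most
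\begin{equation}\label{e:chain}
C^{n+r}\big(g(x,y)*F_n*g(y,z)\big)(t+t_n),\qquad t_n=n+1+2(n\ell+r).
\end{equation}
There are at most $n$ pairs $(i,j)$ for each $n$. So~\eqref{e:anc} holds with $\sigma(\rd t)=\sum_{n\ge1}nC^{n+r}F_n(t+t_n)\,\rd t$.

\emph{Step 3: the mass of $F_n$.} Let $Q(b,b')=\e^{-\alpha(|b|+|b'|)/2}\int f(b,b')$. Suppose that a triple $(b,h,b')$ occurring in $f$ has product $b^{-1}hb'=w$. Then $|b|+d(b^{-1},w)\le|w|+3\ell$, so $b^{-1}$ is at bounded distance from $[e,w]$. Hence there are at most $C(1+|w|)$ such triples. H\"older's inequality gives $\sum_{w\in\bS_m}G(w)^2\le A^2\e^{\alpha m/4}$. Therefore, for every $r'\ge0$,
\[
\sum_{|b|+|b'|\ge r'}Q(b,b')^2\le C\sum_{|w|\ge r'-2\ell}(1+|w|)\e^{-\alpha|w|}G(w)^2\le CA^2\e^{-\alpha r'/2}.
\]
Thus $\|Q\|\le CA$ and $\|Q\id_{B_r^c}\|\le CA\e^{-\alpha r/4}$, and
\begin{equation}\label{e:mass}
\int F_n\le\e^{\alpha r}|B_r|\,\|Q\id_{B_r^c}\|^{n-1}\|Q\|\le C^rA\,(CA\e^{-\alpha r/4})^{n-1}.
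\end{equation}
Taking $r$ to be a large multiple of $\log A$, rounded up, proves (i).

For (ii), let $|z|$ be large, take $x=e$, and take $y$ in the middle third of $[e,z]$. A path as in (ii) has $n\ge|z|/(3\ell)$. When such a path first reaches $z$, it can wait there for a unit of time with probability $\e^{-1}$. So its probability is at most $\e$ times the integral over $t$ of the sum of~\eqref{e:chain} over these pairs $(i,j)$. By~\eqref{e:mass} and $G\le A$, this is at most $C'|S|^{-2|z|}$ if $r$ is large.
\end{proof}

\subsection{Proof of Theorem~\ref{T:anc}}

\begin{proof}
Suppose that $A<\infty$, and let $A^{C_2}$ bound the mass in Proposition~\ref{P:anc}(i) for $\kappa'=\kappa$. At most $A^C$ sites satisfy $G(y)\ge\e^{-1}A^{-C_2}$. So if $|x|>A^C+1$, there is $y\in[e,x]$ with $1\le|y|\le A^C+1$ and $G(y)<\e^{-1}A^{-C_2}$. For this point $G(x)\le\e^{-1}G(y^{-1}x)$. Iterating,
\begin{equation}\label{e:decay}
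G(x)\le A^C\exp(-|x|/A^C).
\end{equation}
Next use Lemma~\ref{L:diag}(ii), and split each Green function at a projection $y$ of $b$ on $[e,x]$. Since $\sum_bG(y,b)^3\le A^3$,
\[
\E N_x^2\le C\sum_bG(b)G(b,x)^2\le A^C\sum_{y\in[e,x]}G(y)G(y,x)^2 .
\]
As a function of $x$, the term with $d(y,x)=k$ has $\ell^p$ norm at most $A^2\max_{\bS_k}G$. Summing over $k$ with~\eqref{e:decay} gives $\|\E N_\cdot^2\|_p\le A^{C_3}$, where $C_3$ does not depend on $A$, $\lambda$ or $s$.

Now take $\lambda=\lambda_2$ and $s>0$. Since $G(x)\le\P(x\in\sP)/s$, Lemma~\ref{L:back} shows that $A<\infty$. Let $N^0_x$ be the undiscounted occupation time. Then $N_x\le(N_x^0\wedge L)+N_x^2/L$, so Lemma~\ref{L:occ} gives
\[
A\le2+C(\varepsilon)L^\varepsilon+A^{C_3}/L .
\]
With $L=A^{C_3}$ and $\varepsilon=1/(2C_3)$, this yields $A\le C\sqrt A$. So $A$ is bounded independently of $s$. Letting $s\downarrow0$ and using monotonicity, we find that $A\le C$ for all $\lambda\le\lambda_2$ and $s\ge0$. This proves (i) and (ii).

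For (iii), let $\bar G$ be the Green function at $\lambda=\lambda_2$, $s=0$. We have
\[
\e^{s\tau_x}N_x^2\le2\iint_{t'\le t}\e^{-st}\id\{x\in\xi_t,\,x\in\xi_{t'}\}\,\rd t'\rd t .
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{L:diag}(ii), and the same splitting as above,
\[
G(x)^2\le Cu(x)\sum_bG(b)G(b,x)\bar G(b,x)\le Cu(x)\sum_{y\in[e,x]}G(y)G(y,x)\e^{-\gamma d(y,x)} .
\]
Put $\rho_n=\max_{|x|\le n}G(x)/u(x)$. Since $u(y)u(y^{-1}x)\le u(x)$, dividing by $u(x)^2$ gives $\rho_n^2\le C\rho_n\sum_{k\le n}\rho_k\e^{-\gamma k}$. For a large fixed $m$, the terms with $k>m$ contribute at most $\rho_n^2/2$. The other terms have $\rho_k\le CK^m$. Hence $\rho_n\le C$, and (iii) follows from~\eqref{e:u}.
\end{proof}

Theorem~\ref{T:1} is the case $s=0$.

\section{Growth for Green functions}\label{s:growth}

Put $\eta=\sum_xG(x)^2\in(0,\infty]$.

\begin{thm}\label{T:growth}
There is $\theta=\theta(\lambda,s)\in[0,C]$ such that, uniformly in $n$, $\lambda$ and $s$,
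\[
\sum_{x\in\bS_n}G_\lambda(e,x)\asymp H(\lambda)^n,\qquad\sum_{x\in\bS_n}G(x)^2\asymp\e^{-\theta n},\qquad\eta\asymp1/\theta .
\]
Moreover, $\theta(\lambda_2,0)=0$, $\theta>0$ if $s>0$, and $1<H(\lambda_2)\le\e^{\mathsf v/2}$.
\end{thm}

\begin{proof}
We argue as in~\cite[\S3]{SWX}. For $k\in\{1,2\}$ let $a_n=\sum_{\bS_n}G^k$. Theorem~\ref{T:anc}(ii) gives $a_{m+n}\le Ca_ma_n$. The map $(x,y)\mapsto xhy$ of (H2) sends $\bS_m\times\bS_n$ into $\bigcup_{j\le c_0}\bS_{m+n+j}$. It has bounded multiplicity, because $x$ is at bounded distance from $[e,xhy]$. So Theorem~\ref{T:anc}(iii) gives $a_ma_n\le C\sum_{j\le c_0}a_{m+n+j}\le Ca_{m+n}$. Fekete's lemma yields the first two estimates.

By Lemma~\ref{L:back} and Theorem~\ref{T:anc}(iii), $G\in\ell^{q}$ for every $q>2$. H\"older's inequality then shows that $\theta\ge0$, and~\eqref{e:u} shows that $\theta\le C$. Summing over $n$ gives $\eta\asymp1/\theta$. For $s>0$, \eqref{e:speed} gives $G(x)\le\e^{-s\varepsilon_0|x|}G_\lambda(e,x)+\varepsilon_0|x||S|^{-|x|}$, so $\theta>0$.

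Suppose that $\theta(\lambda_2,0)>0$. Then $\|G_{\lambda_2}\|<\infty$ by (H3). Increase the rate by $\varepsilon$ and sum over the additional arrows that a path uses. This gives
\[
G_{\lambda_2+\varepsilon}\le\sum_{k\ge0}\varepsilon^kG_{\lambda_2}(PG_{\lambda_2})^k ,
\]
which is finite for small $\varepsilon$. That contradicts local survival above $\lambda_2$. So $\theta(\lambda_2,0)=0$.

Finally, at $\lambda_2$ we have $c\le\sum_{\bS_n}G^2\le C\e^{-\gamma n}\sum_{\bS_n}G$ and $\sum_{\bS_n}G\le C|\bS_n|^{1/2}$. These give the two bounds on $H(\lambda_2)$.
\end{proof}

\begin{lemm}\label{L:conv}
\begin{enumerate}[(i)]
\item $(GG)(x)\asymp(1+|x|)\,\eta\,G(x)$, where both sides may be infinite.
\item For each $\beta>0$, $\sum_b\e^{-\beta|b|}G(b)G(b,x)\le C(\beta)\,G(x)$. In particular, $\sum_bG(b)^2G(b,x)\le CG(x)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $y_b$ be a projection of $b$ on $[e,x]$. By Theorem~\ref{T:anc} and~\eqref{e:proj},
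\[
G(b)G(b,x)\asymp G(x)G(y_b,b)^2,\qquad G(y,b)\le C\e^{-\gamma d(y,y_b)}G(y_b,b)\quad(y\in[e,x]).
\]
So $G(b)G(b,x)\asymp G(x)\sum_{y\in[e,x]}G(y,b)^2$, and summing over $b$ gives (i). For (ii), note that $|b|\ge|y_b|+d(y_b,b)-2\kappa$. The sum is therefore at most
\[
CG(x)\sum_{y\in[e,x]}\e^{-\beta|y|}\sum_b\e^{-\beta d(y,b)}G(y,b)^2 ,
\]
and the double sum is bounded because $\theta\ge0$.
\end{proof}

\section{Hausdorff dimension of limit set}\label{s:dim}

In this section $s=0$ and $H=H(\lambda)$.

\begin{thm}\label{T:dim}
Let $\lambda\in[1/2,\lambda_2]$. If $H<1$, the process dies out almost surely. If $H>1$, it survives with positive probability, and almost surely on survival $\limsup M_n^{1/n}=H$ and $\dim_H(\Lambda,d_a)=\log_aH$.
\end{thm}

If $H<1$, then $\sum_xG(x)<\infty$, so the process dies out. Assume that $H>1$. Since $d_a$ is comparable with $d_*^{(\log a)/\alpha}$, we may take $d_a=d_*$ and $a=\e^\alpha$. Put $\bar M=\limsup M_n^{1/n}$. As $\E M_n\le CH^n$, the Borel--Cantelli lemma gives $\bar M\le H$ almost surely. It remains to show that $\log_aH\le\dim_H\Lambda\le\log_a\bar M$ on survival.

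\subsection{Proof for upper bound}

By Proposition~\ref{P:anc}(ii) and the Borel--Cantelli lemma, almost surely every $z\in\sP$ with $|z|$ large admits a point $z'\in\sP$ with
\[
|z|/4\le|z'|\le3|z|/4,\qquad\gp z{z'}\ge|z'|-r .
\]
Iterate this to get $z_0=z,z_1,z_2,\dots$, for as long as the lengths are large. Hyperbolicity and induction give $\gp z{z_k}\ge|z_k|-r-\delta$. So for all large $n$, every $z\in\sP$ with $|z|\ge4n$ lies within $d_*$-distance $Ca^{-|x|}$ of some $x\in\sP$ with $n\le|x|\le4n$. These finitely many closed balls cover $\Lambda$. The sum of the $h$-th powers of their diameters is at most $C\sum_{m\ge n}M_ma^{-hm}$, which tends to $0$ if $a^h>\bar M$. This proves the upper bound.

\subsection{Proof for lower bound}

Let $x,y\in\bS_n$ and let $w$ be a projection of $y$ on $[e,x]$. Then $|w|$ is within $1/2$ of $\gp xy$, and $d(w,x)$ and $d(w,y)$ are within $2\kappa$ of $n-|w|$. For any $b$, at most one of $\gp be_w$, $\gp bx_w$, $\gp by_w$ exceeds $\kappa+\delta$. So in Lemma~\ref{L:diag}(ii) at least two of the three Green functions can be split at $w$. Summing over $b$ with Lemma~\ref{L:conv}(ii) gives
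\[
\E[N_xN_y]\le CG(w)G(w,x)G(w,y).
\]
Fix $h>0$ with $a^h<H$, and let $\chi_n=H^{-n}\sum_{x\in\bS_n}N_x\delta_x$. By Theorem~\ref{T:growth}, $\E\chi_n(\Gamma)\ge c$ and
\[
\E\iint a^{h\gp xy}\,\rd\chi_n(x)\,\rd\chi_n(y)\le CH^{-2n}\sum_{k\le n}a^{hk}H^kH^{2(n-k)}\le C .
\]
This energy dominates $\chi_n(\Gamma)^2$. By the Paley--Zygmund and Markov inequalities, with probability at least some $c'>0$ the measure $\chi_n$ has mass at least $c'$ and energy at most $1/c'$. By Fatou's lemma, with probability at least $c'$ this happens for infinitely many $n$.

On that event, take a weak limit $\chi$ in $\Gamma\cup\partial\Gamma$ along a random subsequence of these $n$. It is a nonzero measure on $\Lambda$. Testing against the continuous kernels $d_*^{-h}\wedge L$ and letting $L\to\infty$ shows that $\iint d_*^{-h}\,\rd\chi\,\rd\chi<\infty$. Frostman's lemma gives $\P(\dim_H\Lambda\ge h)\ge c'$. In particular, survival has positive probability.

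Elements of $\Gamma$ act on $\partial\Gamma$ by bi-Lipschitz maps. So on $\{\xi_t\ne\emptyset\}$, the conditional probability of $\{\dim_H\Lambda\ge h\}$ given the process up to time $t$ is at least $c'$. By L\'evy's zero--one law, this event holds almost surely on survival. Letting $h\uparrow\log_aH$ completes the proof of Theorem~\ref{T:dim}. \qed

\section{Critical exponent}\label{s:exp}

Let $\Delta_{r,r'}(x)$ be the probability that $(e,0)\to(x,r+r')$ and that all infection paths between these two points are at the same site at time $r$. Put
\[
D(x)=\int_0^\infty\!\!\int_0^\infty\e^{-s(r+r')}\Delta_{r,r'}(x)\,\rd r\,\rd r' .
\]
Since $\Delta_{r,r'}\le T_{r+r'}\le T_rT_{r'}$, we have for $s>0$
\begin{equation}\label{e:Ds}
D\le-\partial_sG\le GG .
\end{equation}
The bound $D\le GG$ also holds for $s=0$.

The function $D$ is also a derivative in $\lambda$. Let the recovery rate be a variable $\varrho$. A new recovery mark at time $r$ destroys a connection exactly when it falls on a point shared by all connecting paths. Russo's formula for Poisson processes~\cite[Chapter 19]{LP} therefore gives $-\partial_\varrho T_t=\int_0^t\Delta_{r,t-r}\,\rd r$. The formula applies after conditioning on the arrows, since only finitely many sites can then be reached by time $t$. By a change of time, the Green function with rates $(\lambda,\varrho)$ is $\varrho^{-1}G_{\lambda/\varrho}$, and the function $D$ with these rates is $\varrho^{-2}$ times that with rates $(\lambda/\varrho,1)$. It follows that for $s=0$ the function $\lambda G_\lambda(x)$ is absolutely continuous on $[1/2,\lambda_2]$, and
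\begin{equation}\label{e:Dl}
\partial_\lambda(\lambda G_\lambda)=D\qquad\text{almost everywhere.}
\end{equation}
The heart of this section is the converse of $D\le GG$.

\begin{prop}\label{P:D}
There is $s_0>0$ such that $D\ge c\,GG$ for all $\lambda\in[1/2,\lambda_2]$ and $s\in[0,s_0]$.
\end{prop}

\subsection{The triangle diagram}

\begin{lemm}\label{L:W}
Let $\lambda=\lambda_2$ and $s=0$. For all $t$ and $x$,
\[
\int_0^t(T_rT_{t-r})(x)\,\rd r\le C(1+|x|)G(x).
\]
\end{lemm}

\begin{proof}
For functions of time, write $f\preceq f'$ if $f\le\sigma*f'$ for a finite measure $\sigma$ that does not depend on the group elements involved. Put $W=\sum_yT(y)*T(y)$. Splitting at a projection of $b$ with~\eqref{e:anc} gives
\[
\sum_bT(b)*T(b,x)\preceq\sum_{y\in[e,x]}T(y)*T(y,x)*W .
\]
So it suffices to show that $W$ is bounded. Put $[f]=\sup_t\int_t^{t+1}f$ and $W_n=\sum_{|y|\le n}T(y)*T(y)$. Then $[W_n]<\infty$. Since $W(t+r)\ge\e^{-r}W(t)$ for $r\ge0$, it suffices to prove that $[W_n]^2\le C[W_n]$. The idea is to run two independent processes towards a distant site. The sum of their passage times increases along the geodesic, so it falls in a given unit interval only a bounded number of times.

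Fix $t$. Let $z$ range over the sites with $n\le|z|\le n+c_0$, and put $I(z)=\{y\in B_n:\gp ez_y\le c_0\}$. Let $E(y,r)$ be the event that $y\in\xi_r$, that $y$ has no recovery mark in $[r,r+1]$, and that some infection path from $(y,r+1)$ reaches $z$. Its probability is $\e^{-1}T_r(y)u(y,z)$. With two independent graphical representations, put
\[
X_z=\sum_{y\in I(z)}\iint_{t\le r_1+r_2\le t+1}\id_{E^1(y,r_1)}\id_{E^2(y,r_2)}\,\rd r_1\rd r_2 .
\]
Since $\theta=0$, we have $\sum_{\bS_m}u^2\asymp1$ for all $m$. Given $y\in B_n$, apply (H2) to $y$ and the points of $\bS_{n-|y|}$. This shows that $\sum_{z:y\in I(z)}u(y,z)^2\ge c$. Hence
\begin{equation}\label{e:first}
\sum_z\E X_z\ge c\int_t^{t+1}W_n,\qquad\sum_z\P(X_z>0)\le\sum_zu(z)^2\le C .
\end{equation}

For the second moment, consider two terms $(y,r_1,r_2)$ and $(y',r_1',r_2')$ of $X_z$ with $|y|\le|y'|$. Both sites are at bounded distance from $[e,z]$, so $\gp e{y'}_y\le C$ and $\gp yz_{y'}\le C$. In particular, $u(y,z)\le CG(y,y')G(y',z)$. For each $i$, keep only the later of the two connections to $z$. This gives
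\[
\P\big(E(y,r_i)\cap E(y',r_i')\big)\le C\,\P(y\in\xi_{r_i},\,y'\in\xi_{r_i'})\,G(y',z).
\]
For at least one $i$ we have $r_i'\le r_i+1$. For this $i$ we may instead keep the connection from $(y,r_i+1)$, which gains a factor $G(y,y')$. Put $F_{y,y'}(r)=\int\P(y\in\xi_r,\,y'\in\xi_{r'})\,\rd r'$. Since $\sum_{z:y'\in I(z)}G(y',z)^2\le C$, we obtain
\begin{equation}\label{e:second}
\sum_z\E X_z^2\le C\Big[\sum_{y,y'}G(y,y')\,F_{y,y'}*F_{y,y'}\Big],
\end{equation}
where the sum is over $y,y'\in B_n$ with $\gp e{y'}_y\le C$.

Apply Lemma~\ref{L:diag}(ii), and split $T(b)$ at a projection $w$ of $b$ on $[e,y]$. This gives
\[
F_{y,y'}\preceq\sum_{w\in[e,y]}T(w)*m_{w^{-1}y,\,y^{-1}y'},\qquad m_{h,h'}=\sum_{b:\,\gp bh\le\kappa}G(b,hh')\,T(b)*T(b,h).
\]
The pairs that occur satisfy $\gp e{hh'}_h\le C$. So by Theorem~\ref{T:anc}(ii) and Lemma~\ref{L:conv}(ii),
\[
\int m_{h,h'}\le CG(h)\sum_bG(b)^2G(b,hh')\le CG(h)G(hh')\le CG(h)^2G(h').
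\]
In $F_{y,y'}*F_{y,y'}$ there are two points of $[e,y]$. Call them $w$ and $wh_0$, with $w$ the one nearer to $e$, and write $y=wh_0h$ and $y'=yh'$. Use $T(wh_0)\preceq T(w)*T(h_0)$, and sum first over $w\in B_n$, which produces $W_n$. The right side of~\eqref{e:second} is then at most
\[
C[W_n]\sum_{h_0,h,h'}G(h')G(h_0)\int m_{h_0h,h'}\int m_{h,h'}\le C[W_n]\sum_{h_0,h,h'}G(h_0)^3G(h)^4G(h')^3\le C[W_n].
\]
By~\eqref{e:first} and the Cauchy--Schwarz inequality, $(\int_t^{t+1}W_n)^2\le C[W_n]$. Take the supremum over $t$.
\end{proof}

For $R\ge1$ define
\[
\Theta_{v,v'}(x)=(T_{v+1}T_{v'+1})(x)\;T_{v+v'+R+2}(x).
\]

\begin{lemm}\label{L:key}
With $C_R=\e^{(1+2\lambda_2)R}$ and a constant $C$ independent of $R$, we have entrywise
\begin{equation}\label{e:key}
T_rT_{r'}\le C_R\,\Delta_{r,r'+R}+C\int_0^r\!\!\int_0^{r'}T_{r-v}\,\Theta_{v,v'}\,T_{r'-v'}\,\rd v'\rd v .
\end{equation}
\end{lemm}

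\begin{proof}
Fix $x$ and $b$, and let $t=r+R+r'$. Let $E$ be the event that $(e,0)\to(b,r)$ and $(b,r+R)\to(x,t)$. Let $E'$ be the event that some infection path from $(e,0)$ to $(x,t)$ avoids the segment $\{b\}\times[r,r+R]$. Let $J$ be the event that no arrow or recovery mark touches this segment. Then $\P(J)\ge1/C_R$, and $J$ is independent of $(E,E')$. On $J\cap E\setminus E'$ the connection holds, and all connecting paths pass through $(b,r)$. These events are disjoint for different $b$. Hence
\[
(T_rT_{r'})(x)=\sum_b\P(E)\le C_R\Delta_{r,r'+R}(x)+\sum_b\P(E\cap E').
\]
On $E\cap E'$, the avoiding path separates for the last time from the path to $(b,r)$ at an arrow leaving some point $(y,r-v)$. It first meets the path from $(b,r+R)$ at an arrow entering some point $(y',r+R+v')$. This gives five disjoint connections. By the Mecke formula, the BK inequality and~\eqref{e:harnack}, $\P(E\cap E')$ is at most
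\[
C\sum_{y,y'}\iint T_{r-v}(y)\,T_{v+1}(y,b)\,T_{v'+1}(b,y')\,T_{v+v'+R+2}(y,y')\,T_{r'-v'}(y',x)\,\rd v'\rd v .
\]
Summing over $b$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:D}]
Let $0<s\le1/(R+2)$. Multiply~\eqref{e:key} by $\e^{-s(r+r')}$ and integrate. This gives
\[
GG\le\e\, C_RD+C\,G\Theta G,\qquad\Theta=\iint\e^{-s(v+v')}\Theta_{v,v'}\,\rd v\,\rd v' .
\]
Integrate first along lines on which $v+v'$ is constant. By Lemma~\ref{L:W} and monotonicity in $\lambda$,
\[
\Theta(x)\le C\e^{-\gamma|x|/2}\int_R^\infty g_t(x)\,\rd t .
\]
The last integral is at most $G(x)$. For each $x$ it tends to $0$ as $R\to\infty$, uniformly in $\lambda$ and $s$, because $G_{\lambda_2}(e,x)<\infty$. Also $G(x)\ge K^{-|x|}/2$. So given $\varepsilon>0$, we can choose $R$ such that $\Theta(x)\le\varepsilon\e^{-\gamma|x|/4}G(x)$ for all $x$. Lemma~\ref{L:conv}(ii) then gives $G\Theta G\le C\varepsilon\,GG$.

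Since $s>0$, the matrix $GG$ is finite by Theorem~\ref{T:growth} and Lemma~\ref{L:conv}(i). So for small $\varepsilon$ the last term can be absorbed. The case $s=0$ follows by monotone convergence.
\end{proof}

\subsection{Critical exponent for \texorpdfstring{$H(\lambda)$}{H}}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Take $s=0$. By~\eqref{e:Dl}, Proposition~\ref{P:D} and Lemma~\ref{L:conv}(i), for $\lambda<\lambda'\le\lambda_2$,
\[
\log\frac{\lambda'G_{\lambda'}(e,x)}{\lambda G_\lambda(e,x)}\asymp(1+|x|)\int_\lambda^{\lambda'}\eta .
\]
In particular, $I(\lambda)=\int_\lambda^{\lambda_2}\eta$ is finite. Summing over spheres and taking exponential growth rates gives
\[
\log H(\lambda')-\log H(\lambda)\asymp\theta(\lambda,0)-\theta(\lambda',0)\asymp\int_\lambda^{\lambda'}\eta .
\]
Since $\theta(\lambda_2,0)=0$, we have $\theta\asymp I$, and so $\eta\asymp1/I$. Thus $-(I^2)'=2I\eta\asymp1$ almost everywhere. Hence $I\asymp\sqrt{\lambda_2-\lambda}$ and $\eta\asymp(\lambda_2-\lambda)^{-1/2}$, which proves~\eqref{e:main}.

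So $H$ is continuous and strictly increasing. We have $H(\lambda_2)>1$, and $H(1/2)<1$ because $\sum_xG_{1/2}(e,x)\le2$. By Theorem~\ref{T:dim}, the point at which $H=1$ is $\lambda_1$. The assertions for $\lambda\le\lambda_2$ now follow from Theorems~\ref{T:growth} and~\ref{T:dim}. If $\lambda>\lambda_2$, then $\P(\sP=\Gamma)>0$, and L\'evy's zero--one law shows that $\sP=\Gamma$ almost surely on survival.
\end{proof}

\subsection{Return probability at the critical point}

\begin{proof}[Proof of Theorem~\ref{T:3}]
Take $\lambda=\lambda_2$.

\emph{Step 1: integrated bounds.} By~\eqref{e:Ds} and Proposition~\ref{P:D}, $-\partial_s\log G(x)\asymp(1+|x|)\eta$ for $s\in(0,s_0]$. The preceding argument, with $s$ in place of $\lambda_2-\lambda$, gives $\eta\asymp s^{-1/2}$. From now on $G$ denotes $G_{\lambda_2}$. Integrating in $s$,
\[
\int(1-\e^{-st})T_t(x)\,\rd t\le C(1+|x|)G(x)\sqrt s,\qquad\int(1-\e^{-st})T_t(e)\,\rd t\ge c\sqrt s .
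\]
The first estimate gives the upper bound
\begin{equation}\label{e:tail}
\int_t^\infty T_r(x)\,\rd r\le C(1+|x|)G(x)(1+t)^{-1/2}.
\end{equation}
The second then gives $c\sqrt s\le Cs\sqrt t+\int_t^\infty T_r(e)\,\rd r$. Take $s$ to be a small multiple of $1/t$ and use~\eqref{e:tail} again. We find a constant $C_4$ such that
\begin{equation}\label{e:low}
\int_t^{C_4t}T_r(e)\,\rd r\ge ct^{-1/2}\qquad(t\ge1).
\end{equation}

\emph{Step 2: the triangle in operator norm.} Put $\psi(t)=\|T_t\|_2^2$ and $\vartheta(v,v')=\|\Theta_{v,v'}\|$. The function $\vartheta$ is symmetric, because $\Theta_{v',v}$ is the adjoint of $\Theta_{v,v'}$. Since $T_t\le2G$, Theorem~\ref{T:growth} and~\eqref{e:speed} show that $\psi(t)\le C(1+t)$. With (H3) they also show that $\|T_t\|$ grows at most polynomially.

By duality, (H3) gives $\|(ff')\id_{\bS_n}\|_2\le C(1+n)^{k_0}\|f\|_2\|f'\|_2$. So with $t=v+v'+R+2$,
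\begin{equation}\label{e:RD}
\|\Theta_{v,v'}\id_{\bS_n}\|\le C(1+n)^{2k_0}\sqrt{\psi(v+1)\psi(v'+1)}\ \max_{\bS_n}T_t .
\end{equation}
Also $\|\Theta_{v,v'}\id_{\bS_n}\|\le\sum_{\bS_n}\Theta_{v,v'}$. Integrate over the region $\tau\le t\le2\tau$. By Lemma~\ref{L:W} and~\eqref{e:tail}, the second bound gives $C(1+n)^2\tau^{-1/2}$. Since $\max_{\bS_n}T_t\le C\e^{-\gamma n}$, the first gives $C\tau^3(1+n)^{2k_0}\e^{-\gamma n}$. Use the second bound for $n$ up to a large multiple of $\log\tau$, and the first beyond that. The integral of $\vartheta$ over the region is then at most $C\tau^{-1/2}(\log\tau)^3$. With $\vartheta_1(v)=\int\vartheta(v,v')\,\rd v'$, summing over dyadic $\tau$ gives
\begin{equation}\label{e:small}
\int(1+v)^{2/5}\vartheta_1(v)\,\rd v\to0\qquad\text{as }R\to\infty .
\end{equation}

\emph{Step 3: a first pointwise bound.} Take $r=r'$ in~\eqref{e:key}, and recall that $\Delta_{r,r+R}\le T_{2r+R}$. For $s\in(0,1]$ let $m=\sup_r\e^{-sr}\|T_r\|$, which is finite. Taking operator norms and using~\eqref{e:small} with $R$ large gives $m^2\le C_R\e^Rm+m^2/2$. Letting $s\downarrow0$, we get $\sup_r\|T_r\|<\infty$. By~\eqref{e:markov} it follows that
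\begin{equation}\label{e:mono}
\psi(t)\le C\psi(r)\quad(r\le t),\qquad T_t(x)\le\psi(t/2).
\end{equation}
Now evaluate~\eqref{e:key} at $e$, again with $r=r'$. Since
\[
(T_{r-v}\Theta_{v,v'}T_{r-v'})(e)\le\tfrac12\vartheta(v,v')\big(\psi(r-v)+\psi(r-v')\big),
\]
we obtain
\begin{equation}\label{e:renew}
\psi(r)\le C_RT_{2r+R}(e)+C(\vartheta_1*\psi)(r).
\end{equation}
Multiply by the submultiplicative weight $(1+r)^{2/5}$ and integrate over a bounded interval $[0,t]$. By~\eqref{e:small}, the last term can be absorbed for large $R$. By~\eqref{e:tail}, this gives $\int_0^\infty(1+r)^{2/5}\psi(r)\,\rd r<\infty$. Hence $\psi(t)\le C(1+t)^{-7/5}$ by~\eqref{e:mono}.

\emph{Step 4: the sharp bound.} We now have
\[
\max_{\bS_n}T_t\le C\min\{\e^{-\gamma n},t^{-7/5}\}\le C\e^{-\gamma n/21}t^{-4/3}.
\]
Summing~\eqref{e:RD} over $n$ gives $\vartheta(v,v')\le C(v+v'+R)^{-4/3}(1+v)^{-7/10}(1+v')^{-7/10}$. Therefore
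\begin{equation}\label{e:th}
\vartheta_1(v)\le C(1+v)^{-7/10}(v+R)^{-31/30}\le CR^{-7/30}(1+v)^{-3/2},
\end{equation}
with $C$ independent of $R$.

For $t\ge1$, integrate~\eqref{e:renew} against the subadditive weight $\omega(r)=\min\{r/t,1\}$. We have $\int\omega\,(\vartheta_1*\psi)\le\int\omega\vartheta_1\int\psi+\int\vartheta_1\int\omega\psi$. For a large fixed $R$ the last product can be absorbed, and~\eqref{e:tail} and~\eqref{e:th} give $\int\omega\psi\le Ct^{-1/2}$. By~\eqref{e:mono}, $\psi(t)\le C(1+t)^{-3/2}$, and hence $T_t(e)\le C(1+t)^{-3/2}$.

Conversely, \eqref{e:low} and~\eqref{e:mono} give $\psi(r)\ge c(1+r)^{-3/2}$. The upper bound on $\psi$ and~\eqref{e:th} give $(\vartheta_1*\psi)(r)\le CR^{-7/30}(1+r)^{-3/2}$. So for a large fixed $R$, \eqref{e:renew} yields $T_{2r+R}(e)\ge c(1+r)^{-3/2}$ for all $r\ge0$. For $t\le R$ use $T_t(e)\ge\e^{-t}$.
\end{proof}

\begin{thebibliography}{99}
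\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
\bibitem{A} A. Ancona, Positive harmonic functions and hyperbolicity, in \emph{Potential Theory: Surveys and Problems}, Lecture Notes in Math. 1344, Springer, 1988.
\bibitem{BW} D. J. Barsky and C. C. Wu, Critical exponents for the contact process under the triangle condition, \emph{J. Stat. Phys.} 91 (1998).
\bibitem{BG} C. Bezuidenhout and G. Grimmett, Exponential decay for subcritical contact and percolation processes, \emph{Ann. Probab.} 19 (1991).
\bibitem{C} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, \emph{Pacific J. Math.} 159 (1993).
\bibitem{DWY} M. Dussaule, L. Wang and W. Yang, Branching random walks on relatively hyperbolic groups, \emph{Ann. Probab.} 53 (2025); arXiv:2211.07213.
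\bibitem{FS} K. Fujiwara and Z. Sela, The rates of growth in a hyperbolic group, \emph{Invent. Math.} 233 (2023).
\bibitem{GGPY} I. Gekhtman, V. Gerasimov, L. Potyagailo and W. Yang, Martin boundary covers Floyd boundary, \emph{Invent. Math.} 223 (2021).
\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{G} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{GL} S. Gou\"ezel and S. P. Lalley, Random walks on co-compact Fuchsian groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem{dlH} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \emph{C. R. Acad. Sci. Paris S\'er. I} 307 (1988).
\bibitem{Hu} I. Hueter, Anisotropic contact process on homogeneous trees, arXiv:math/0109047.
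\bibitem{HL} I. Hueter and S. P. Lalley, Anisotropic branching random walks on homogeneous trees, \emph{Probab. Theory Related Fields} 116 (2000).
\bibitem{H19} T. Hutchcroft, Percolation on hyperbolic graphs, \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{HP} T. Hutchcroft and M. Pan, Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions, arXiv:2412.15895.
\bibitem{L99} S. P. Lalley, Growth profile and invariant measures for the weakly supercritical contact process on a homogeneous tree, \emph{Ann. Probab.} 27 (1999).
\bibitem{L06} S. P. Lalley, The weak/strong survival transition on trees and nonamenable graphs, in \emph{Proceedings of the ICM, Madrid 2006}, Vol. III.
\bibitem{LS97} S. P. Lalley and T. Sellke, Hyperbolic branching Brownian motion, \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem{LS98} S. P. Lalley and T. Sellke, Limit set of a weakly supercritical contact process on a homogeneous tree, \emph{Ann. Probab.} 26 (1998).
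\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.
\bibitem{Li} T. M. Liggett, \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}, Springer, 1999.
\bibitem{P} R. Pemantle, The contact process on trees, \emph{Ann. Probab.} 20 (1992).
\bibitem{Sch} R. H. Schonmann, The triangle condition for contact processes on homogeneous trees, \emph{J. Stat. Phys.} 90 (1998).
\bibitem{SWX} V. Sidoravicius, L. Wang and K. Xiang, Limit set of branching random walks on hyperbolic groups, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{St} A. M. Stacey, The existence of an intermediate phase for the contact process on trees, \emph{Ann. Probab.} 24 (1996).
\bibitem{Z} Y. Zhang, The complete convergence theorem of the contact process on trees, \emph{Ann. Probab.} 24 (1996).
\end{thebibliography}

\end{document}
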